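\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\CG}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\wmin}{w_{\min}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\MCG}{MCG}

\title{Computing the Hempel distance of\\ strongly irreducible Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that decides whether the Hempel distance of a Heegaard splitting is at most $2$ and, if it is not, computes it exactly.
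Consequently, the distance of every strongly irreducible splitting is computable, and the disjoint curve property is decidable.
We also compute the exact distance in the curve graph from a curve to the disc set of a compression body.
Previously, the Hempel distance was known to be computable only up to an additive error, by work of Masur and Schleimer.
\end{abstract}

\section{Introduction}

Hempel \cite{Hem} defined the \emph{distance} $d(V,W)$ of a Heegaard splitting $M=V\cup_S W$ as the distance, in the curve graph $\CG(S)$, between the sets $\D(V)$ and $\D(W)$ of curves that bound discs on the two sides.
This integer controls much of the topology of $M$.
The splitting is strongly irreducible when $d(V,W)\ge2$, and has the disjoint curve property of Thompson \cite{Tho} when $d(V,W)\le2$.
If $M$ is closed and $d(V,W)\ge3$, then $M$ is hyperbolic, by \cite{Hem} and geometrisation.
Larger values bound from below the genus of essential surfaces \cite{Har,Sch} and of alternative Heegaard surfaces \cite{ST}.

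For two \emph{curves}, the distance in $\CG(S)$ can be computed exactly \cite{Lea,Sha,BMM,Wat}.
Bell and Webb \cite{BW} do so in polynomial time on a fixed surface, and Baroni \cite{Bar} estimates it in time that is polynomial in the surface as well.
The Hempel distance is a minimum over infinitely many pairs of curves in a graph that is not locally finite, so these algorithms only give upper bounds for it.
Masur and Schleimer \cite{MS} compute it up to an additive error depending on the genus.
To our knowledge, no algorithm was known to decide whether $d(V,W)\le k$ for any single value of $k$, or to find the distance from one curve to a disc set.
We start with the second problem.

\begin{theorem*}
Let $V$ be a compression body with positive boundary $S$, and let $c$ be a curve on $S$.
There is an algorithm to compute the distance in $\CG(S)$ from $c$ to $\D(V)$.
\end{theorem*}

Our main result concerns two disc sets.

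\begin{theorem*}
Let $V\cup_SW$ be a Heegaard splitting of genus at least $2$ of a compact orientable $3$-manifold.
There is an algorithm to compute $\max\{d(V,W),2\}$.
In particular, the condition $d(V,W)\le k$ is decidable for every $k\ge2$, and the distance of a strongly irreducible splitting is computable.
\end{theorem*}

One algorithm works for all genera, and there is no hypothesis on the manifold.
The theorem has two limitations: it does not distinguish between the distances $0$, $1$, and $2$, and we obtain no useful bound on the running time.
For one important class of manifolds, the classification of Colding, Gabai, and Ketover \cite{CGK} removes the first limitation.

\begin{corollary*}
There is an algorithm to compute the distance of any Heegaard splitting of a closed non-Haken hyperbolic $3$-manifold.
\end{corollary*}

We prove the main theorem by bounding the complexity of one interior vertex of some shortest path from $\D(V)$ to $\D(W)$.
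A complicated vertex has a large projection to a subsurface $Z$ whose boundary is not complicated.
For most proper subsurfaces $Z$, Masur and Schleimer's classification of holes for the disc complex lets us reroute the path through an uncomplicated curve in $Z$ or next to it.
This fails when $Z$ is $S$ itself or the complement of one non-separating curve.
In these cases the two disc sets follow each other for a long time in $\CG(Z)$, and a pigeonhole argument gives a symmetry that brings the path closer.
A priori, this symmetry only extends over smaller compression bodies inside $V$ and $W$; the same phenomenon appears in the work of Biringer, Johnson, and Minsky \cite{BJM}.
We use Johannson's finiteness theorem to find one that extends over all of $M$.

Section~\ref{sec:prelim} collects the facts we need about subsurface projections and compression bodies, and controls the projections of the discs obtained by surgery.
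Section~\ref{sec:one} treats one disc set, and Section~\ref{sec:two} treats two.
A table of the constants follows the last section.

\section{Surfaces, curves, and discs}\label{sec:prelim}

Throughout, $S$ is a closed oriented surface of genus $g\ge2$.
It is given to our algorithms by a triangulation, and curves on it are given by normal coordinates, as in \cite[\S2]{Bar}.
Curves are simple, closed, and essential, and are taken up to isotopy.
We write $i(a,b)$ for the geometric intersection number.

\subsection{Subsurface projection}

\step{Definitions.}
A \emph{subsurface} of $S$ is compact and connected, has essential boundary, and is not a pair of pants.
Annuli and $S$ itself are allowed.
For a non-annular subsurface $Y$, the \emph{curves of $Y$} are those that are not peripheral in $Y$.
They are the vertices of the curve graph $\CG(Y)$, which is the Farey graph if $Y$ is a one-holed torus or a four-holed sphere.
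We write $Z\sqsubseteq Y$ if $Z$ is isotopic into $Y$ and is not an annulus parallel to $\partial Y$, and $Z\sqsubset Y$ if moreover $Z\ne Y$.

A curve \emph{misses} $Z$ if it can be isotoped off $Z$, and \emph{cuts} $Z$ otherwise.
We denote by $\pi_Z$ the subsurface projection of \cite{MM2}, so that $\pi_Z(c)$ is non-empty exactly when $c$ cuts $Z$.
For curves or sets of curves $X$ and $X'$, we put
\[
d_Z(X,X')=\diam_{\CG(Z)}\pi_Z(X\cup X').
\]
The symbol $d$ without a subscript denotes the least distance between two subsets of $\CG(S)$.

\begin{proposition}\label{prop:facts}
There is a constant $K\ge1$, computable from $g$, with the following properties.
\begin{enumerate}
\item\label{f:hyp} Every $\CG(Z)$ is $K$-hyperbolic.
\item\label{f:lip} For all curves $a$ and $b$, we have $d_Z(a,b)\le K(i(a,b)+1)$.
\item\label{f:nest} If $Z\sqsubset Y$ and $c'\in\pi_Y(c)$ cuts $Z$, then $c$ cuts $Z$ and $d_Z(c,c')\le K$.
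\item\label{f:bgi} If $Z\sqsubset Y$ and all the vertices of a geodesic in $\CG(Y)$ cut $Z$, then their projections to $Z$ form a set of diameter at most $K$.
\item\label{f:bdry} If $d_Z(a,b)>K$, then $i(a,\partial Z)\le2\,i(a,b)$.
\end{enumerate}
Moreover, there is a computable function $F$ with the following property.
\begin{enumerate}\setcounter{enumi}{5}
\item\label{f:wat} If $d_Z(a,b)\le n$ for every $Z$ cut by both $a$ and $b$, then $i(a,b)\le F(g,n)$.
\end{enumerate}
\end{proposition}

Item~\ref{f:hyp} is due to Masur and Minsky \cite{MM1}; see \cite{HPW} for an explicit constant.
Items~\ref{f:lip} and~\ref{f:nest} are elementary; see \cite{MM2,BKMM}.
Item~\ref{f:bgi} is the bounded geodesic image theorem \cite{MM2}, with the uniform constant of Webb \cite{Web}.
Item~\ref{f:bdry} holds because, when $d_Z(a,b)$ is large, every arc of $a\cap Z$ meets $b$.
Item~\ref{f:wat} follows from Watanabe's effective bound for intersection numbers \cite{Wat}.

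We will often combine items~\ref{f:nest} and~\ref{f:bgi} as follows.
\begin{equation}\label{eq:bgi}
\parbox{.85\linewidth}{Let $Z\sqsubset Y$. If a geodesic in $\CG(Y)$ from $\pi_Y(a)$ to $\pi_Y(b)$ stays at distance at least $2$ from some component of $\partial Z$, then $a$ and $b$ cut $Z$ and $d_Z(a,b)\le3K$.}
\end{equation}
We will enlarge $K$ twice, in Lemma~\ref{lem:bicorn} and in Theorem~\ref{thm:holes}.

\subsection{Bicorns}

Let $a$ and $b$ be curves in minimal position.
Following \cite{PS}, a \emph{bicorn} of $a$ and $b$ is a simple closed curve made of one subarc of $a$ and one subarc of $b$.
Bicorns are essential, and we count $a$ and $b$ among them.
Similarly, a \emph{unicorn} of two properly embedded arcs in minimal position is an embedded arc made of an initial segment of each.

We use two known facts.
First, a bicorn of $a$ and $b$ lies within a universal distance of every geodesic from $a$ to $b$ in $\CG(S)$ (see \cite{PS} and \cite[Proposition 3.1]{Bow}).
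Second, the projection to $\CG(Z)$ of a unicorn of two arcs in $Z$ lies within a universal distance of every geodesic between the projections of these arcs \cite[\S\S4--5]{HPW}.
The next lemma extends the first fact to subsurfaces.

\begin{lemma}[Projections of bicorns]\label{lem:bicorn}
After enlarging $K$, the following hold for every bicorn $c$ of $a$ and $b$ and every subsurface $Z$ cut by $c$.
\begin{enumerate}
\item\label{b:geo} If $Z$ is not an annulus, then $\pi_Z(c)$ lies within distance $K$ of a geodesic with endpoints in $\pi_Z(\{a,b\})$.
\item\label{b:diam} We have $d_Z(c,\{a,b\})\le4\,d_Z(a,b)+K$.
\item\label{b:cross} If $Z=S\setminus z$ for a non-separating curve $z$ with $i(c,z)\ge3$, then $\pi_Z(c)$ lies within distance $K$ of $\pi_Z(a)$ or of $\pi_Z(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Z\neq S$.
Put $a$, $b$, and $\partial Z$ pairwise in minimal position.
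If $Z$ is not an annulus, push out of $Z$ every triangle that they form.
The arcs of $a\cap Z$ and $b\cap Z$ are then in minimal position in $Z$, with endpoints free to slide.
A lift $\tilde c$ of $c$ to the universal cover of $S$ is a concatenation of \emph{segments}, two for each period, which lie alternately in lifts of $a$ and of $b$.

\step{Reduction to four arcs.}
Suppose that $Z$ is not an annulus, and consider the tree dual to the lifts of $\partial Z$.
If $c$ is not isotopic into $Z$, then the deck transformation associated to $\tilde c$ has an axis in this tree, and the axis passes through a component $\tilde Z$ of the preimage of $Z$.
Each period advances along the axis by at least one edge.
Hence two suitable consecutive periods of $\tilde c$ start strictly before $\tilde Z$ and end strictly after it.
If $c$ is isotopic into $Z$, we take instead one period, and the component $\tilde Z$ preserved by the deck transformation.

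Each of the at most four segments in question meets $\tilde Z$ in at most one arc.
Call the images of these arcs in $Z$ the \emph{pieces}.
Each piece is a subarc of $c$ that lies in $a$ or in $b$.
Let $e$ be the essential arc or curve of $Z$ determined by the passage of $\tilde c$ through $\tilde Z$.
For a curve $y$ of $Z$, the lifts of $y$ that account for $i(e,y)$ separate the universal cover, so our segments must cross them.
Therefore $i(e,y)$ is at most the total number of crossings of $y$ with the pieces.
In particular, if this number is universally bounded, then so is $d_Z(c,y)$.

\step{Comparison with a unicorn.}
If $a$ misses $Z$, then all the pieces lie in $b$, and a curve of $\pi_Z(b)$ crosses each of them at most twice.
The case in which $b$ misses $Z$ is symmetric.
So suppose that both curves cut $Z$.
Let $\alpha$ be an arc of $a\cap Z$ or, if $a$ lies in $Z$, an essential arc of $Z$ disjoint from $a$.
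Define $\delta$ in the same way from $b$, and keep all arcs and curves in minimal position.
If $\delta$ crosses each piece at most twice, then $c$ has projection close to that of $\delta$, and hence to that of $b$.

Otherwise, let $\delta'$ be the shortest initial segment of $\delta$ that meets some piece $s\subset a$ three times.
Trim $\delta'$ and $s$ to the subarcs spanned by these three points.
The union of these subarcs is a graph of rank two.
It does not lie in a disc or in a collar of $\partial Z$.
Indeed, give the interior of $Z$ a cusped hyperbolic metric.
A lift of a simple geodesic does not cross its translates under a parabolic element, so it crosses at most two translates of any other such lift.
Since $Z$ is not a pair of pants, a neighbourhood of our graph therefore contains a curve $y$ of $Z$ that runs along each edge at most twice.

The arc $\delta'$ crosses each piece in $a$ at most three times, and crosses no piece in $b$.
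The arc $s$ crosses no piece, because $c$ is embedded.
Hence $d_Z(c,y)$ is universally bounded.
Now let $u$ be the unicorn that follows $\alpha$ until it first meets $\delta'$, and then returns along $\delta'$; if $\alpha$ does not meet $\delta'$, put $u=\alpha$.
The part of $u$ in $\alpha$ crosses neither $s$ nor $\delta'$, and the part in $\delta'$ crosses $s$ at most three times.
So $i(u,y)$ is universally bounded as well.
Item~\ref{b:geo} now follows from the fact about unicorns, and it implies item~\ref{b:diam} for non-annular $Z$.

\step{Annuli.}
Let $Z$ be an annulus with core $z$.
By symmetry, we may assume that $a$ cuts $Z$.
In the tree dual to the lifts of $z$, three periods of $\tilde c$ traverse three consecutive edges $z_-$, $z_0$, $z_+$ of the axis.
Let $\tilde a_n$, for $n\in\mathbb Z$, be the translates along $z_0$ of a lift of $a$ that crosses $z_0$.
Up to a universal additive error, $d_Z(a,c)$ is the number of lines $\tilde a_n$ that separate $z_-$ from $z_+$.
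Each such line meets one of the three segments of our subpath that lie in lifts of $b$.
Each of these segments meets at most $d_Z(a,b)$ of the lines $\tilde a_n$, again up to a universal additive error.
This proves item~\ref{b:diam}.

\step{Many crossings.}
In the situation of item~\ref{b:cross}, one period of $\tilde c$ traverses at least three consecutive edges of the axis in the tree dual to the lifts of $z$.
One of its two segments traverses two consecutive edges.
So, in minimal position, some arc of $c\cap Z$ is parallel to an arc of $a\cap Z$ or of $b\cap Z$.
\end{proof}

\subsection{Compression bodies}

\step{Definitions.}
A non-empty multicurve $\Delta$ on $S$ defines a \emph{compression body} $U(\Delta)$.
It is obtained from $S\times[0,1]$ by attaching $2$-handles along $\Delta\times\{0\}$ and filling in the resulting spheres.
We identify $S$ with $S\times\{1\}$, and denote the rest of the boundary by $\partial_-$.
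Handlebodies are the case in which $\partial_-$ is empty.
A Heegaard splitting $V\cup_SW$ is given to our algorithms by two multicurves that define $V$ and $W$.

A \emph{disc} of $V$ is a curve on $S$ that bounds a disc in $V$, and $\D(V)$ is the set of discs.
A curve is \emph{separable} in $V$ if it is disjoint from a disc of $V$.
We write $U\le V$ if $\D(U)\subset\D(V)$.
In this case, $V$ is obtained from $U$ by compressing $\partial_-U$ further.
Each compression lowers the integer
\[
\kappa(U)=\sum_{P\text{ a component of }\partial_-U}(2\operatorname{genus}(P)-1),
\]
which lies between $0$ and $2g-2$.
Thus $U\le V$ implies $\kappa(U)\ge\kappa(V)$, with equality only if $\D(U)=\D(V)$.

\step{Surgery.}
The next lemma is a form of the disc surgery used in \cite{MM3}; see also \cite{Vok}.

\begin{lemma}\label{lem:surgery}
Let $a,b\in\D(V)$.
There is a sequence of discs of $V$ from $a$ to $b$, all bicorns of $a$ and $b$, in which consecutive terms intersect at most twice.
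\end{lemma}

\begin{proof}
Choose spanning discs $A$ and $B$ for $a$ and $b$ that meet only in arcs, and put $A_0=A$.
Given $A_{j-1}$, consider the arcs of $A\cap B$ that meet its interior.
If there are any, choose one that is outermost in $B$ among them.
It cuts off a half-disc $B_j\subset B$ whose interior is disjoint from the interior of $A_{j-1}$.
It also cuts off from $A$ a half-disc $A_j\subset A_{j-1}$.
Then $A_j\cup B_j$ is an embedded disc whose boundary is a bicorn, and this bicorn meets the previous one at most twice.
When no arcs are left, the last bicorn meets $b$ at most twice.
\end{proof}

The following is a quantitative form of a lemma of Casson and Long \cite{CL}.

\begin{lemma}\label{lem:generate}
Let $X$ be a set of at most $n$ curves, any two of which intersect at most $n$ times, and let $X_0\subset X\cap\D(U)$ be non-empty.
There is a multicurve $\Delta$ of discs of $U$ such that $X_0\subset\D(U(\Delta))$, and such that $\Delta$ meets the curves of $X$ a number of times bounded by a computable function of $n$ and $g$.
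\end{lemma}

\begin{proof}
We build $\Delta$ one component at a time, starting from a curve of $X_0$.
Suppose that $c\in X_0$ is not a disc of $U(\Delta)$.
Surger a spanning disc for $c$ in $U$ along outermost arcs of the spanning discs for $\Delta$, until it becomes a union of discs disjoint from them.
The curve $c$ is a product of conjugates of the resulting boundary curves.
So one of these is not null-homotopic in $U(\Delta)$, and we add it to $\Delta$.
The new curve consists of disjoint subarcs of $c$ and at most $i(c,\Delta)$ subarcs of $\Delta$, which bounds its intersections with $X$.
The process stops after at most $3g-3$ steps.
\end{proof}

\step{Facts about $3$-manifolds.}
A compact orientable $3$-manifold is \emph{simple} if it contains no essential sphere, disc, annulus, or torus.
We use the following classical results.

\begin{theorem}\label{thm:classical}
\leavevmode
\begin{enumerate}
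\item\label{c:dist} If $V\cup_SW$ is not simple, or is Seifert fibred, then $d(V,W)\le2$ \textup{\cite{CG,Hem,Sch}}.
\item\label{c:finite} A simple $3$-manifold with non-empty boundary has finite mapping class group \textup{\cite[\S27]{Joh}}.
\item\label{c:alg} There are algorithms to decide whether a $3$-manifold is simple, to decide whether a surface in its boundary is compressible, and to construct the characteristic submanifold of a Haken manifold relative to an incompressible surface in its boundary \textup{\cite[Chapters 4 and 6]{Mat}}.
\end{enumerate}
\end{theorem}

In particular, we can decide whether a given curve is a disc of $V$, and whether it is separable in $V$.

\section{Distance to a disc set}\label{sec:one}

From now on, $\mu$ is a finite set of curves that fills $S$ and contains a disc of each compression body in the input.
The \emph{weight} of a multicurve $c$ is
\[
|c|=\sum_{m\in\mu}i(c,m),
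\]
and the weight of a subsurface $Z$ is $|Z|=|\partial Z|$.
Only finitely many curves and subsurfaces have weight at most a given number, and they can be listed.
By Proposition~\ref{prop:facts}(\ref{f:lip}), we can compute an integer $B_0\ge2$ such that
\[
\diam\pi_Z(\mu)\le B_0\qquad\text{for every subsurface $Z$.}
\]

\subsection{Finding a large projection}

A curve of large weight has a large projection to some subsurface.
We need to find such a subsurface in a finite list that does not depend on the curve.
The argument is in the spirit of the finiteness results for tight geodesics in \cite{MM2,Sha}.

\begin{proposition}\label{prop:find}
Let $Y$ be a non-annular subsurface, $v$ a curve of $Y$, and $\beta$ a number.
One can compute a number $R$ such that the following hold for every curve $c$ of $Y$.
\begin{enumerate}
\item\label{p:step} If $c\ne v$, then either $v$ has a neighbour in $\CG(Y)$ that is closer to $c$ and has weight at most $R$, or there is a subsurface $Z\sqsubset Y$, missed by $v$ and cut by $c$, with $|Z|\le R$ and $d_Z(\mu,c)>\beta$.
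\item\label{p:all} Either $|c|\le R$, or there is a subsurface $Z\sqsubseteq Y$ cut by $c$ with $|Z|\le R$ and $d_Z(\mu,c)>\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both statements by induction on the complexity of $Y$.
For item~\ref{p:step}, let $v=v_0,v_1,\ldots,v_n=c$ be a geodesic.
We claim that, unless $|v_1|$ is below a computable bound, there is a subsurface $Z\sqsubset Y$ of computably bounded weight, missed by $v$ and cut by $v_1$, with $d_Z(\mu,v_1)>\beta+K$.
If $\CG(Y)$ is a Farey graph, we take the annulus about $v$, since the neighbours of $v$ differ by twisting about it.
Otherwise, we apply item~\ref{p:all} to the component of $Y\setminus v$ that contains $v_1$.

If $v_2,\ldots,v_n$ all cut $Z$, then $d_Z(\mu,c)>\beta$ by Proposition~\ref{prop:facts}(\ref{f:bgi}).
This always happens in a Farey graph.
If some $v_j$ with $j\ge2$ misses $Z$, take a component of $\partial Z$ that is a curve of $Y$.
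It is disjoint from $v$ and from $v_j$.
So $j=2$, and this component is a neighbour of $v$ that is closer to $c$.

For item~\ref{p:all}, we may assume that $d_Y(\mu,c)\le\beta$.
Start from a curve of $\pi_Y(\mu)$, and apply item~\ref{p:step} at most $\beta$ times.
Each time, take the largest $R$ given by the finitely many possibilities for the current vertex.
We either find the required subsurface or arrive at $c$.
\end{proof}

\subsection{Flexible subsurfaces}

We say that a proper subsurface $Z$ is \emph{flexible} for $V$ if it is of one of the following types.
\begin{itemize}
\item It is \emph{avoidable}: some disc of $V$ misses $Z$.
\item It is \emph{compressible}: it is not avoidable, and some disc of $V$ is a curve of $Z$.
\item It is a \emph{bundle end}: it is neither avoidable nor compressible, it is not an annulus, and there is an $I$-bundle $T\subset V$ with the following properties.
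The horizontal boundary $\partial_hT$ lies in $S$ and has $Z$ as a component, and some component of the vertical boundary is parallel in $V$ to an annulus of $S$.
\end{itemize}
In the last case, we call that annulus of $S$ \emph{special}.
The bundle end is a \emph{product end} if $\partial_hT$ has two components, and a \emph{twisted end} if $\partial_hT=Z$.
For a twisted end, exchanging the endpoints of the fibres defines an orientation-reversing involution $\sigma_V$ of $Z$.

The next theorem is the classification of holes by Masur and Schleimer, where a \emph{hole} is a subsurface that is not avoidable.
Li \cite{Li} proves a closely related statement.

\begin{theorem}[{\cite[\S\S10--12]{MS}}]\label{thm:holes}
After enlarging $K$, the following hold for every proper subsurface $Z$.
\begin{enumerate}
\item\label{h:diam} If $Z$ is not flexible for $V$, then $\diam\pi_Z(\D(V))\le K$.
\item\label{h:comp} If $Z$ is compressible, then for every $c\in\D(V)$ there is a disc $c'$ of $V$ that lies in $Z$ and satisfies $d_Z(c,c')\le K$.
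\item\label{h:twist} If $Z$ is a twisted end, then $\sigma_V$ moves every point of $\pi_Z(\D(V))$ by at most $K$.
\end{enumerate}
\end{theorem}

Since $\mu$ contains a disc of $V$, item~\ref{h:diam} has the following consequence.
\begin{equation}\label{eq:flex}
\text{If $Z\ne S$ and $d_Z(\mu,c)>B_0+K$ for some $c\in\D(V)$, then $Z$ is flexible.}
\end{equation}

Flexibility is decidable, by Theorem~\ref{thm:classical}(\ref{c:alg}).
Indeed, if $Z$ is of neither of the first two types, then $S\setminus\partial Z$ is incompressible in $V$.
The bundle $T$, if it exists, is then a component of the characteristic submanifold of $(V,S\setminus\partial Z)$, so we can construct it.

\begin{lemma}\label{lem:separable}
Let $Z$ be flexible for $V$.
\begin{enumerate}
\item\label{s:bundle} Suppose that $Z$ is a bundle end.
Every non-peripheral curve in $\partial_hT$ that covers a simple curve in the base of $T$ is separable, and $Z$ contains such a curve.
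So is every boundary curve of $Z$ that is not on the special annulus.
\item\label{s:any} In all cases, one can compute a separable curve that is isotopic into $Z$, possibly peripherally.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the base of $T$, and let $\partial_0P$ be the boundary component corresponding to the special annulus.
Let $\alpha$ be an essential arc of $P$ with both endpoints on $\partial_0P$.
The rectangle over $\alpha$ extends across the region of parallelism to an essential disc in $V$.
Its boundary consists of the two lifts of $\alpha$ to $\partial_hT$ and two arcs in the special annulus.
This proves the statement about boundary curves.

Given a non-peripheral simple curve in $P$, the component of its complement that contains $\partial_0P$ has negative Euler characteristic.
So we can choose $\alpha$ disjoint from that curve, and the curves that cover it are separable.
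For a product end, this applies to every curve of $\partial_hT$.
For a twisted end, it applies to the preimage of any one-sided curve of $P$.
This proves item~\ref{s:bundle}, and item~\ref{s:any} for bundle ends.
For the other two types, every component of $\partial Z$ is separable.
\end{proof}

\subsection{Algorithm for one disc set}

\begin{theorem}[Distance to a disc set]\label{thm:one}
Let $V$ be a compression body, and let $c$ be a curve on $S$.
There is an algorithm to compute $d(c,\D(V))$.
\end{theorem}

\begin{proof}
We can decide whether the distance is $0$, and whether it is at most $1$.
Suppose that it equals $n\ge2$.
We claim that $c$ has a neighbour of computably bounded weight at distance $n-1$ from $\D(V)$.

Let $D$ be a disc nearest to $c$.
Apply Proposition~\ref{prop:find}(\ref{p:step}) in $S$, from $c$ towards $D$, with $\beta=B_0+K$.
The first alternative is our claim.
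In the second, we get a subsurface $Z$ of bounded weight that is missed by $c$, and is flexible by \eqref{eq:flex}.
The curve given by Lemma~\ref{lem:separable}(\ref{s:any}) is separable and disjoint from $c$.
So $n=2$, and this curve is the required neighbour.
Its weight is computably bounded, since there are finitely many possibilities for $Z$.

Thus, for $j\ge2$, we have $d(c,\D(V))\le j$ if and only if $c$ is separable or one of a computable finite list of neighbours of $c$ is at distance at most $j-1$ from $\D(V)$.
We decide this by recursion on $j$.
\end{proof}

\section{Hempel distance}\label{sec:two}

We now fix a Heegaard splitting $M=V\cup_SW$, and put
\[
k=\max\{d(V,W),2\}.
\]
Note that $k\le B_0$.
For a curve $x$, define
\[
\rho(x)=\max\{d(x,\D(V)),1\}+\max\{d(x,\D(W)),1\}.
\]
The minimum of $\rho$ is $k$, and we call $x$ a \emph{witness} if $\rho(x)=k$.
Equivalently, $x=c_j$ with $0<j<k$ in a sequence of curves $c_0,\ldots,c_k$ such that $c_0\in\D(V)$, $c_k\in\D(W)$, and consecutive terms are disjoint or equal.
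We call this sequence a \emph{path} for $x$.

By Theorem~\ref{thm:one}, the function $\rho$ is computable.
It is therefore enough to compute an upper bound for the least weight $\wmin$ of a witness.

Recall that the \emph{Goeritz group} consists of the mapping classes of $S$ that extend over both $V$ and $W$.
It preserves the set of witnesses.

\begin{remark}\label{rmk:search}
Suppose that some decidable condition on the input implies $d(V,W)\le2$.
If the condition holds, then a search through all curves finds one that is separable in both $V$ and $W$, and this bounds $\wmin$.
So, when $\wmin$ exceeds a computable number, the condition fails.
The same applies to any computable finite list of such conditions.
\end{remark}

\subsection{Ordinary subsurfaces}

We call a subsurface \emph{exceptional} if it has the form $S\setminus z$, where $z$ is a non-separating curve that is a disc of neither $V$ nor $W$.
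All other proper subsurfaces are \emph{ordinary}.

\begin{lemma}\label{lem:both}
Let $Z$ be an ordinary subsurface that is flexible for both $V$ and $W$.
Then $d(V,W)\le2$, unless $Z$ is a twisted end for both and $\sigma_V\sigma_W$ is a pseudo-Anosov mapping class of $Z$.
\end{lemma}

\begin{proof}
Up to exchanging $V$ and $W$, there are five cases.
In the first four, we use Lemma~\ref{lem:separable} to find a curve that is separable on both sides.
\begin{itemize}
\item If $Z$ is a bundle end for neither side, take a component of $\partial Z$.
\item If $Z$ is a bundle end for $V$, and is avoidable or a product end for $W$, then every curve of $Z$ is separable in $W$.
Take one that is separable in $V$.
\item If $Z$ is a product end for $V$ and compressible for $W$, take a curve of the other component of $\partial_hT$.
\item Suppose that $Z$ is a twisted end for $V$ and compressible for $W$.
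No component of $\partial Z$ is a disc, since $Z$ is avoidable for neither side.
As $Z$ is ordinary, $S\setminus Z$ has a component other than the special annulus.
Take a boundary curve of that component.
\end{itemize}

In the last case, $Z$ is a twisted end for both sides, with bundles $T_V$ and $T_W$.
If $S\setminus Z$ has a component that is not an annulus, then its boundary curves are separable on both sides.
So suppose that $S\setminus Z$ is a union of annuli, and put $\varphi=\sigma_V\sigma_W$.

If $\varphi$ is reducible and not periodic, then both involutions preserve its canonical reduction system, because they conjugate $\varphi$ to $\varphi^{-1}$.
Each component of this system covers a simple curve in the base of either bundle, so it is separable on both sides.

If $\varphi$ is periodic, then $T_V\cup T_W$ is Seifert fibred.
The components of $V\setminus T_V$ and $W\setminus T_W$ are solid tori or thickened tori, and they are glued to each other along the annuli of $S\setminus Z$.
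So $M$ is a graph manifold.
It is then Seifert fibred or not simple, and Theorem~\ref{thm:classical}(\ref{c:dist}) applies.
\end{proof}

\begin{proposition}[Rerouting]\label{prop:reroute}
One can compute a number $B$, and for every $r$ a number $R_1(r)$, with the following property.
If $\wmin>R_1(r)$, then $d_Z(\mu,x)\le B$ for every witness $x$ and every ordinary subsurface $Z$ with $|Z|\le r$.
\end{proposition}

It will be essential that $B$ does not depend on $r$.

\begin{proof}
We take $B\ge B_0+K+KB_0$, and impose one more condition on it below.
Suppose that $|Z|\le r$ and $d_Z(\mu,x)>B$; in particular, $x$ cuts $Z$.
We must bound $\wmin$.
Let $c_0,\ldots,c_k$ be a path for $x=c_j$.
If $c_0,\ldots,c_j$ all cut $Z$, then $d_Z(c_0,x)\le Kk$, so $Z$ is flexible for $V$ by \eqref{eq:flex}.
Likewise, if $c_j,\ldots,c_k$ all cut $Z$, then $Z$ is flexible for $W$.
We distinguish three cases.
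\begin{itemize}
\item Suppose that $c_s$ and $c_t$ miss $Z$ for some $s<j<t$.
Then a component of $\partial Z$ is disjoint from both, so it is a witness of weight at most $r$.

\item Suppose that $Z$ is missed on one side of $x$ only, say by $c_t$ with $t>j$.
Then $Z$ is flexible for $V$.
Let $y$ be the curve given by Lemma~\ref{lem:separable}(\ref{s:any}).
It is separable in $V$ and disjoint from $c_t$.
Since $t\ge2$, we get $d(y,\D(W))\le k-1$.
So $y$ is a witness, and its weight is bounded in terms of $r$.

\item Suppose that the whole path cuts $Z$.
Then $Z$ is flexible for both sides.
The exception in Lemma~\ref{lem:both} is a decidable condition on $Z$, since the Nielsen--Thurston type is decidable (see, for instance, \cite{Bar}).
By Remark~\ref{rmk:search}, we may assume that $Z$ is a twisted end for both sides and that $\varphi=\sigma_V\sigma_W$ is pseudo-Anosov.
We show that this is impossible when $B$ is large.

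Choose $y\in\pi_Z(\mu)$ and $y'\in\pi_Z(x)$.
Both lie within distance $KB_0$ of $\pi_Z(\D(V))$ and of $\pi_Z(\D(W))$.
By Theorem~\ref{thm:holes}(\ref{h:twist}), each of $\sigma_V$ and $\sigma_W$ moves them by at most $e=2KB_0+K$.
Hence, for $m\ge1$, the involutions $\sigma_V$ and $\sigma_V\varphi^m$ move $y$ and $y'$ by at most $(2m+1)e$.

An isometry that moves the endpoints of a long geodesic by a comparatively small amount acts on the middle of the geodesic as a translation, up to an error controlled by the hyperbolicity constant.
For an involution, the amount of this translation is controlled by the same constant.
So, if $y$ and $y'$ are more than $100((2m+1)e+K)$ apart, then both involutions move the midpoint of a geodesic between them by at most $100K$.
It follows that $\varphi^m$ moves this midpoint by at most $200K$.

On the other hand, the stable translation length of $\varphi$ is at least $1/(162\chi(S)^2)$, by Gadre and Tsai \cite{GT}; see \cite[\S4.3]{Bar} for Farey graphs.
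Fix $m>200\cdot162\,K\chi(S)^2$.
We obtain a contradiction as soon as $B\ge100((2m+1)e+K)+B_0+K$.\qedhere
\end{itemize}
\end{proof}

\subsection{Shortening by the Goeritz group}

We now turn to the remaining subsurfaces.
In the next statement, note that $L$ does not depend on $Y$.

\begin{proposition}[Shortening]\label{prop:shorten}
Given a number $\beta$, one can compute a number $L=L(\beta)$.
Given also a subsurface $Y$ that is exceptional or equal to $S$, one can compute a number $R_2=R_2(\beta,Y)$.
These have the following property.
Suppose that $\wmin>R_2$, and that $x$ is a witness such that
\begin{itemize}
\item[\textup{(i)}] $d_Y(\mu,x)>2L$, and
\item[\textup{(ii)}] $d_Z(\mu,x)\le\beta$ for every $Z\sqsubset Y$ with $|Z|\le R_2$ and $d_Y(\mu,\partial Z)\le L$.
\end{itemize}
Then there is an element $h$ of the Goeritz group such that $h(Y)=Y$ and
\[
d_Y(\mu,h(x))<d_Y(\mu,x)-B_0.
\]
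\end{proposition}

\begin{proof}
We keep track of two kinds of estimate.
The letter $C$ denotes numbers that are computable from $g$, $B_0$, and $\beta$ alone; its value may change from line to line.
We will choose $L$ in the fourth step, and it will be much larger than all these numbers.
A quantity is \emph{bounded} if it is at most a number computable from the input, $\beta$, and $Y$.
We take $R_2$ larger than all such bounds that occur.
When $Y$ is exceptional, we write $Y=S\setminus z$.

\step{Discs along a geodesic.}
Let $c_0,\ldots,c_k$ be a path for $x$.
All its terms cut $Y$, because $z$ is neither a disc nor, as $\wmin>|z|$, a witness.
So $d_Y(x,c_0)\le C$ and $d_Y(x,c_k)\le C$.

We choose two discs $a$ and $b$ of $V$.
If $Y=S$, or if $z$ is not separable in $V$, let $a$ be a disc of $V$ in $\mu$, and let $b=c_0$.
Otherwise, $Y$ is compressible, and we use Theorem~\ref{thm:holes}(\ref{h:comp}) to replace these two discs by discs that lie in $Y$.
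A suitable $a$ can be found by a search that does not involve $x$.
In both cases, $|a|$ is bounded and
\begin{equation}\label{eq:ends}
d_Y(\mu,a)\le C,\qquad d_Y(x,b)\le C.
\end{equation}

Let $\gamma$ be a geodesic in $\CG(Y)$ from $\pi_Y(\mu)$ to $\pi_Y(x)$.
Consider the sequence of discs from $a$ to $b$ given by Lemma~\ref{lem:surgery}.
Every disc cuts $Y$, so the projections of consecutive terms are at most $C$ apart.
By Lemma~\ref{lem:bicorn}(\ref{b:geo}) and \eqref{eq:ends}, they all lie within distance $C$ of $\gamma$.
Hence, for each integer $t\in[L/3,2L/3]$, there is a bicorn $D_t\in\D(V)$ of $a$ and $b$ such that
\[
d_Y(D_t,\gamma(t))\le C.
\]
The same construction for $W$ gives discs $E_t\in\D(W)$.

When $Y$ is exceptional, each $c\in\{D_t,E_t\}$ has two further properties.
\begin{equation}\label{eq:z}
i(c,z)\le2,\qquad d_{A}(\mu,c)\le C\quad\text{for the annulus $A$ about $z$.}
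\end{equation}
The first follows from Lemma~\ref{lem:bicorn}(\ref{b:cross}), since $\gamma(t)$ is far from both ends of $\gamma$.
For the second, say that $c=D_t$.
If $z$ is separable in $V$, then $c$ lies in $Y$ and misses $A$.
If not, then $A$ is not flexible for $V$, and we apply \eqref{eq:flex}.

\step{The discs have bounded weight.}
Let $c=D_t$, and let $c'\in\pi_Y(c)$.
Then $d_Y(\mu,c')\le L$.
Consider a subsurface $Z\sqsubset Y$ cut by $c'$, with $|Z|\le R_2$.
If $d_Y(\mu,\partial Z)>L$, then \eqref{eq:bgi} gives $d_Z(\mu,c')\le C$.
Otherwise, $\partial Z$ is far from $\pi_Y(x)$ by (i).
So \eqref{eq:bgi} and \eqref{eq:ends} show that $x$ and $b$ cut $Z$, with $d_Z(x,b)\le C$.
Then (ii) gives $d_Z(\mu,b)\le C$, and Lemma~\ref{lem:bicorn}(\ref{b:diam}) gives
\begin{equation}\label{eq:proj}
d_Z(\mu,c)\le5\,d_Z(\mu,a)+C.
\end{equation}
The right-hand side is bounded in terms of $|a|$, independently of $Z$ and of $R_2$.
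By Proposition~\ref{prop:find}(\ref{p:all}), if $R_2$ is large enough, then $|c'|$ is bounded.

If $Y=S$, then $c=c'$.
Otherwise, the set $\pi_Y(c)$ and the inequalities \eqref{eq:z} leave a computable finite list of possibilities for $c$.
So $|D_t|$ is bounded, and in the same way $|E_t|$ is bounded.

\step{Nearby discs have few intersections.}
Let $c$ and $c^*$ be two of our discs, on either side, whose indices differ by at most $\ell$.
We claim that
\begin{equation}\label{eq:near}
d_Z(c,c^*)\le\ell+C\qquad\text{for every $Z$ cut by both.}
\end{equation}
This is clear for $Z=Y$.
If $Y$ is exceptional and $Z\not\sqsubseteq Y$, then $Z$ is cut by $z$ or is the annulus about $z$, and the claim follows from \eqref{eq:z}.

So let $Z\sqsubset Y$, and assume that $d_Z(c,c^*)>2B_0+3K$.
One of the two discs is more than $B_0+K$ away from $\mu$ in $\CG(Z)$.
By Proposition~\ref{prop:facts}(\ref{f:bdry}) and the previous step, $|Z|$ is bounded, and hence at most $R_2$.
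By \eqref{eq:bgi}, $\partial Z$ lies within distance $C$ of $\gamma([L/3,2L/3])$.
In particular $d_Y(\mu,\partial Z)\le L$, so the estimate \eqref{eq:proj} applies to both discs.
Moreover, $\partial Z$ is far from $\pi_Y(\mu)$, so \eqref{eq:bgi} and \eqref{eq:ends} give $d_Z(\mu,a)\le C$, and similarly on the side of $W$.
This proves \eqref{eq:near}.

By Proposition~\ref{prop:facts}(\ref{f:wat}), we conclude that
\begin{equation}\label{eq:int}
i(c,c^*)\le F(g,\ell+C).
\end{equation}
This bound depends neither on $Y$ nor on $L$.

\step{Stabilising the compression bodies.}
For an interval $I\subset[L/3,2L/3]$ with integer endpoints, let $\kappa_V(I)$ be the largest value of $\kappa(U)$ among compression bodies $U\le V$ such that $D_t\in\D(U)$ for all $t\in I$.
Define $\kappa_W(I)$ in the same way from the discs $E_t$.
These integers lie between $0$ and $2g-2$, and they do not decrease when $I$ shrinks.

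Let $\Phi$ be a computable function with $\Phi(\ell)\ge\ell$, to be specified in the last step; it will depend only on $g$, $B_0$, and $\beta$.
Put $\ell_0=1$ and $\ell_{j+1}=\Phi(\ell_j)$, and choose $L\ge3\ell_{4g}+6$.
Start from an interval of length $\ell_{4g}$.
Whenever the current interval has length $\ell_{j+1}$ and contains an interval of length $\ell_j$ with a larger value of $\kappa_V+\kappa_W$, pass to the smaller interval.
This happens fewer than $4g$ times.
So we find a number $\ell$ and an interval $I$ of length $\Phi(\ell)$ such that
\[
\kappa_V(J)=\kappa_V(I)\quad\text{and}\quad\kappa_W(J)=\kappa_W(I)
\]
for every interval $J\subset I$ of length $\ell$.
Fix compression bodies $V'\le V$ and $W'\le W$ that realise $\kappa_V(I)$ and $\kappa_W(I)$.

Let $J=[t,t+\ell]\subset I$.
Let $X$ consist of the discs $D_s$ and $E_s$ for $s\in J$, together with $z$ if $Y$ is exceptional.
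Apply Lemma~\ref{lem:generate} in $V'$, with $X_0=\{D_s:s\in J\}$, to obtain a multicurve $\Delta_t$.
Then $U(\Delta_t)\le V'$, and
\[
\kappa(U(\Delta_t))\le\kappa_V(J)=\kappa(V').
\]
So $\Delta_t$ defines the whole of $V'$.
In the same way, we find a multicurve $\Gamma_t$ that defines $W'$.
By \eqref{eq:z}, \eqref{eq:int}, and Lemma~\ref{lem:generate}, all intersection numbers in the configuration
\[
\Omega_t=(D_t,\ \Delta_t,\ \Gamma_t,\ \partial Y)
\]
are at most a computable function of $\ell$, $g$, $B_0$, and $\beta$.
For the intersections between $\Delta_t$ and $\Gamma_t$, we add the components of $\Delta_t$ to $X$ before the second application of the lemma.
Hence the configurations $\Omega_t$ lie in at most $n(\ell)$ orbits of $\MCG(S)$, where $n(\ell)$ is computable from the same data.

\step{A repeated configuration.}
Let $N=V'\cup_SW'$.
If we repeat the construction of $\Delta_t$ and $\Gamma_t$ with $\mu$ added to $X$, the second step shows that $V'$ and $W'$ are defined by multicurves of bounded weight.
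So $N$ belongs to a computable finite list.
If $N$ is not simple, then $d(V,W)\le d(V',W')\le2$ by Theorem~\ref{thm:classical}(\ref{c:dist}).
By Remark~\ref{rmk:search}, we may therefore assume that $N$ is simple.

By Theorem~\ref{thm:classical}(\ref{c:finite}), the orientation-preserving homeomorphisms of $N$ induce a finite group of mapping classes of $\partial N$.
The surface $\partial N$ has at most $2g$ components, each of genus at most $g$.
So this group has order at most $q=(2g)!\,(84g)^{2g}$.

Let $P$ be an integer larger than $B_0+C$, for the constant $C$ in the last display of this proof, and define
\[
\Phi(\ell)=(q\cdot n(\ell)+1)\cdot P+\ell.
\]
Then there are times $t_0<\cdots<t_q$ in $I$, pairwise at least $P$ apart, and mapping classes $h_0,\ldots,h_q$ such that $h_j(\Omega_{t_0})=\Omega_{t_j}$.
Each $h_j$ preserves $Y$, $\D(V')$, and $\D(W')$, so it extends to a homeomorphism of $N$.
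Two of these extensions, say those of $h_i$ and $h_j$ with $i<j$, are isotopic on $\partial N$.
So $h=h_ih_j^{-1}$ has an extension to $N$ that is the identity on $\partial N$.
Extending it by the identity on $M\setminus N$, we see that $h$ lies in the Goeritz group.

Finally, $h(D_{t_j})=D_{t_i}$, and these two discs lie close to $\gamma(t_j)$ and $\gamma(t_i)$.
Therefore
\[
d_Y(\mu,h(x))\le d_Y(\mu,D_{t_i})+d_Y(D_{t_j},x)\le d_Y(\mu,x)-P+C,
\]
which is less than $d_Y(\mu,x)-B_0$.
\end{proof}

\subsection{Algorithm for two disc sets}

It remains to combine the two propositions.
We first shorten in the exceptional subsurfaces, in the order in which a geodesic meets them, and then in $S$.

\begin{theorem}[Hempel distance algorithm]\label{thm:main}
Let $V\cup_SW$ be a Heegaard splitting.
There is an algorithm to compute $\max\{d(V,W),2\}$.
\end{theorem}

\begin{proof}
Let $B$ be as in Proposition~\ref{prop:reroute}, and put
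\[
L_1=L(B),\qquad B_1=\max\{B,\ 2L_1+2K,\ B_0+K\},\qquad L_0=L(B_1).
\]
We assume that $\wmin$ is larger than each of finitely many computable numbers, which arise below, and derive a contradiction.
The largest of these numbers is then an upper bound $R_3$ for $\wmin$.
The algorithm returns the minimum of $\rho$ over the curves of weight at most $R_3$, computed by Theorem~\ref{thm:one}.

Fix $p_0\in\mu$, and let $n$ be the least distance in $\CG(S)$ from $p_0$ to a witness.

\step{An initial segment of bounded weight.}
For $0\le t\le2L_0+1$, we construct a curve $p_t$ of computably bounded weight, such that $p_0,\ldots,p_t$ extends to a geodesic of length $n$ that ends at a witness.
Suppose that $p_t$ has been constructed, and let $x$ be such a witness.
Since $|p_t|<\wmin$, we have $x\ne p_t$.

If $Y=S\setminus p_t$ is not an exceptional subsurface, put $x_t=x$.
If it is, then every $Z\sqsubset Y$ is ordinary.
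By Proposition~\ref{prop:reroute} with $r=R_2(B,Y)$, hypothesis (ii) of Proposition~\ref{prop:shorten} holds for every witness, with $\beta=B$.
Applying that proposition repeatedly, we obtain an element $h$ of the Goeritz group that fixes $p_t$, such that the witness $x_t=h(x)$ satisfies
\begin{equation}\label{eq:angle}
d_Y(\mu,x_t)\le2L_1.
\end{equation}
We have $d(p_t,x_t)=n-t$.
By the minimality of $n$, the path $p_0,\ldots,p_t$ extends to a geodesic of length $n$ that ends at $x_t$.

Now apply Proposition~\ref{prop:find}(\ref{p:step}) in $S$, from $p_t$ towards $x_t$, with $\beta=B_1$.
A subsurface missed by $p_t$ is either ordinary or equal to $S\setminus p_t$.
So the second alternative is excluded by Proposition~\ref{prop:reroute} and \eqref{eq:angle}.
The first alternative gives $p_{t+1}$.
At each stage there are only finitely many possibilities for $p_t$, so all the bounds we have used can be computed in advance.

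\step{Shortening in $S$.}
Let $\gamma$ be a geodesic of length $n$ that extends $p_0,\ldots,p_{2L_0+1}$ and ends at a witness $x$.
Then $d_S(\mu,x)\ge n>2L_0$, which is hypothesis (i) of Proposition~\ref{prop:shorten} for $Y=S$ and $\beta=B_1$.
To check hypothesis (ii), let $Z$ be a proper subsurface with $|Z|\le R_2(B_1,S)$ and $d_S(\mu,\partial Z)\le L_0$.
\begin{itemize}
\item If $Z$ is ordinary, then $d_Z(\mu,x)\le B$ by Proposition~\ref{prop:reroute}.
\item If $Z=S\setminus z$ is exceptional and $z$ is not a vertex of $\gamma$, then every vertex of $\gamma$ cuts $Z$.
So $d_Z(\mu,x)\le B_0+K$ by Proposition~\ref{prop:facts}(\ref{f:bgi}).
\item Otherwise, $Z=S\setminus p_t$ is exceptional, with $t\le L_0$.
There are geodesics from $p_{t+1}$ to $x_t$ and from $p_{t+1}$ to $x$ that avoid $p_t$.
So $d_Z(x_t,x)\le2K$, and \eqref{eq:angle} gives $d_Z(\mu,x)\le2L_1+2K$.
\end{itemize}
Proposition~\ref{prop:shorten} now gives a witness $x'$ such that
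\[
d(p_0,x')\le d_S(\mu,x')<d_S(\mu,x)-B_0\le n.
\]
This contradicts the definition of $n$.
\end{proof}

\begin{corollary}
There is an algorithm to compute the distance of any Heegaard splitting of a closed non-Haken hyperbolic $3$-manifold.
\end{corollary}

\begin{proof}
By Casson and Gordon \cite{CG}, such a splitting is reducible or strongly irreducible.
In view of Theorem~\ref{thm:main}, it is enough to decide which.
Colding, Gabai, and Ketover \cite{CGK} construct the finite list of all irreducible splittings of the manifold.
We search simultaneously for a curve in $\D(V)\cap\D(W)$, and for a homeomorphism that takes the given splitting to one on the list.
Exactly one of the two searches succeeds.
\end{proof}

\begin{remark}
The number $2$ in Theorem~\ref{thm:main} enters through Remark~\ref{rmk:search}, which we used twice: for subsurfaces that are flexible on both sides, and for manifolds $N$ that are not simple.
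In both situations we obtain a path of length $2$, and we stop without examining whether a shorter one exists.
Deciding strong irreducibility by this method would require a finer analysis of these two cases, which we have not carried out.
\end{remark}

\section*{Constants}

Each number below can be computed from the Heegaard diagram and from the arguments shown.

\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Constant & Role & Defined in\\
\midrule
$K$ & bounds for curve graphs, bicorns, and holes & Proposition~\ref{prop:facts}\\
$F(g,n)$ & intersection bound from projections & Proposition~\ref{prop:facts}\\
$B_0$ & diameter of the projections of $\mu$ & Section~\ref{sec:one}\\
$B$, $R_1(r)$ & thresholds for ordinary subsurfaces & Proposition~\ref{prop:reroute}\\
$L(\beta)$, $R_2(\beta,Y)$ & thresholds for shortening & Proposition~\ref{prop:shorten}\\
$L_1$ & $L(B)$ & Theorem~\ref{thm:main}\\
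$B_1$ & $\max\{B,2L_1+2K,B_0+K\}$ & Theorem~\ref{thm:main}\\
$L_0$ & $L(B_1)$ & Theorem~\ref{thm:main}\\
$R_3$ & upper bound for $\wmin$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
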